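\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\MM}{{\cal M}}
\newcommand{\WW}{{\cal W}}
\newcommand{\OO}{{\cal O}}
\newcommand{\NN}{{\cal N}}
\newcommand{\VV}{{\cal V}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ric}{\operatorname{ric}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\fin}{\hspace*{\fill}$\Box$\medskip}

\theoremstyle{change}
\newtheorem{enonce}{}[section]
\newtheorem{de}[enonce]{Definition}
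\newtheorem{prop}[enonce]{Proposition}
\newtheorem{lem}[enonce]{Lemma}
\newtheorem{te}[enonce]{Theorem}
\newtheorem{cor}[enonce]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{notation}[enonce]{Notation}
\newtheorem{rem}[enonce]{Remark}
\newtheorem{remnot}[enonce]{Remark/Notation}
\newtheorem{importantrem}[enonce]{Important Remark}
\newtheorem{reminder}[enonce]{Reminder}
\newtheorem{example}[enonce]{Example}

\begin{document}

\begin{center}
{\bf CLOSED PSEUDO-RIEMANNIAN MANIFOLDS WITH HOLONOMY $\SU(p,q)$ OVER EVERY PROJECTIVE MANIFOLD}\medskip\\
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}
\parbox{.88\textwidth}{\small {\bf Abstract.} We solve the Calabi problem, in any signature, for compact complex manifolds fibred in nondegenerate complex tori over a K\"ahler base. In indefinite signature this base may be of general type. For instance, let $X$ be a projective $n$-fold whose canonical bundle is the square of an ample, base point free line bundle. Then $X\times\TT^{2n+2}$ carries a complete Ricci-flat metric with holonomy exactly $\SU(2n,1)$. We deduce that every projective manifold is a homotopy retract of a closed manifold with holonomy $\SU(p,1)$, that $G\times\Z^6$ is the fundamental group of a closed manifold with holonomy $\SU(4,1)$ for every projective group $G$, and that closed manifolds with holonomy $\SU(p,q)$ have unbounded Betti numbers for each $(p,q)$ with $pq\geqslant2$. Other examples have an infinite fundamental group with property~(T).\medskip

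\noindent{\bf M.S.C.\@ 2020:} 53C29, 53C50, 32Q25, secondary 53C25, 32Q55.}
\end{center}

We build here a large class of closed Ricci-flat manifolds of indefinite signature with a parallel complex structure, and we compute their holonomy groups.\\

\noindent{\bf Motivation.} The parallel endomorphism fields of an irreducible Riemannian metric form an algebra isomorphic to $\R$, $\C$ or $\mathbb H$. C.\@ Boubel \cite{boubel} proved that, for an indecomposable metric of any signature, the semi-simple part of this algebra has one of eight types: these three, and five others that require a neutral signature. He also parametrised the corresponding germs of metrics and described their Ricci curvature. Once the germs are known, the next step in a holonomy problem is to find the closed manifolds that carry them.

In the Riemannian K\"ahler case, this step rests on Yau's theorem \cite{yau}, which turns algebraic varieties into manifolds with holonomy $\SU(n)$. These are severely constrained. Their fundamental group is finite and their holomorphic tensors are parallel \cite{beauville}, and it is a well-known question whether they have finitely many topological types in each dimension.

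In indefinite signature the Monge--Amp\`ere equation is no longer elliptic, and there is no general existence theorem. In complex dimension two, J.\@ Petean \cite{petean} showed that only tori, hyperelliptic surfaces and primary Kodaira surfaces carry Ricci-flat indefinite K\"ahler metrics. In higher dimension, the closed examples we know from the literature live, up to finite covers and to products with definite Calabi--Yau manifolds, on tori, nilmanifolds and solvmanifolds, see {\em e.g.\@} \cite{fps,latorre-ugarte}. This might suggest that the indefinite theory is even more constrained than the definite one. So we ask:
\begin{center}
How rich may the topology of a closed manifold with holonomy $\SU(p,q)$ be?
\end{center}
It turns out to be at least as rich as that of all projective manifolds, as soon as there is one negative complex direction.

The ingredients are classical. Compact families of complex tori with non constant periods and trivial monodromy go back to Blanchard, Atiyah and Calabi \cite{blanchard,atiyah,calabi}. They yield non-K\"ahler manifolds with trivial canonical bundle, which have been studied with definite, non closed Hermitian forms, see \cite{fei,lin-zheng}. Semi-flat K\"ahler metrics are due to Greene, Shapere, Vafa and Yau \cite{gsvy}, see also \cite{hein-tosatti}. We combine the two, through a constant symplectic form which is an {\em indefinite} polarisation of all the fibres. The Weil--Petersson term in the semi-flat equation then changes its sign, and it can absorb the negative Ricci curvature of a base of general type.\\

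\noindent{\bf Contents and structure of the article.} In Part 1 we prove the existence theorem for torus fibrations, Theorem \ref{existence}, by reducing it to Yau's theorem on the base.\medskip

Part 2 contains {\bf our main theorem}, Theorem \ref{main}. It associates a closed manifold with holonomy $\SU(p,q)$ to a suitable map $\varphi:X\to\PP^k$, for example to a finite, linearly nondegenerate one with $K_X\simeq\varphi^\ast\OO(2)$. We state it in \S\ref{statement} and prove it in \S\ref{proofmain}. In \S\ref{consequences} we show that such an $X$ exists above every projective manifold, and we draw the topological consequences, Corollary \ref{topology}.\medskip

In Part 3 we go back to the list of \cite{boubel}, and show that the mechanism used here is proper to the K\"ahler type. We also say what remains open.\\

\noindent{\bf General setting and some general notation.} Manifolds are connected. A pseudo-K\"ahler metric $g$ on a complex manifold $(\MM,J)$ has Levi-Civita connection $D$, curvature $R$, K\"ahler form $\omega=g(J\,\cdot\,,\cdot\,)$ and Ricci form $\rho=\ric(J\,\cdot\,,\cdot\,)$. Its {\em complex signature} is $(p,q)$ if its real signature is $(2p,2q)$. The word ``K\"ahler'' alone refers to positive definite metrics. The holonomy group is the full one, not only its neutral component. We denote by $K_\MM$ the canonical bundle and by $\TT^d$ the real torus of dimension $d$. The curvature form of a Hermitian line bundle is $-\ii\partial\overline\partial\log|e|^2$, with $e$ a local holomorphic frame; it represents $2\pi c_1$. That of $\OO(1)$ on the complex projective space $\PP^k$ is denoted by $\omega_{FS}$. A {\em projective group} is the fundamental group of a complex projective manifold.

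\section{The Calabi problem for torus fibrations}

\subsection{Semi-flat metrics of any signature}

\begin{reminder}\label{ricciform}
In any signature, $\rho=-\ii\partial\overline\partial\log|\det(g_{a\overline b})|$ in holomorphic coordinates. So $\rho$ is the curvature form of the Hermitian metric that the volume form of $g$ defines on $K_\MM^{-1}$. Suppose that $\MM$ is compact, that $\rho=0$, and that $\Omega$ is a nowhere vanishing holomorphic section of $K_\MM$. Then $\log|\Omega|^2$ is pluriharmonic, hence constant. So $\Omega$ is parallel and the holonomy group lies in $\SU(p,q)$.
\end{reminder}

\begin{te}\label{yau} {\bf [Yau]} {\rm \cite{yau}} Let $X$ be a compact K\"ahler manifold. Each closed real $(1,1)$-form representing $2\pi c_1(X)$ is the Ricci form of exactly one K\"ahler metric in each K\"ahler class.
\end{te}

\begin{de}\label{period}
Let $X$ be a complex manifold and $(V,\sigma)$ a real symplectic vector space of dimension $2m$. A {\em period map} is a smooth map $j:X\to\End(V)$ such that:
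$$j^2=-\Id,\qquad \sigma(j\,\cdot\,,j\,\cdot\,)=\sigma,\qquad \dd_{J\xi}j=j\,\dd_\xi j\quad\text{for all }\xi\in TX.$$
\end{de}

The form $\gamma_x:=\sigma(\,\cdot\,,j_x\,\cdot\,)$ is symmetric and nondegenerate. {\em We do not require it to be definite.} We set $F_x:=\ker(j_x+\ii)\subset V\otimes\C$.

\begin{lem}\label{local}
Let $j$ satisfy the first two conditions of Definition \ref{period}.\smallskip

\noindent{\bf (i)} The almost complex structure $J=J_X\oplus j$ of $X\times V$ is integrable if and only if $F$ is a holomorphic subbundle of $X\times(V\otimes\C)$, if and only if $j$ is a period map.\smallskip

\noindent{\bf (ii)} Suppose this holds, and let $g_X$ be a K\"ahler metric on $X$. Then $g=g_X+\gamma$ is a pseudo-K\"ahler metric on $X\times V$, with K\"ahler form $\omega_X+\sigma$. With $\pi$ the projection on $X$ and $\WW:=(V\otimes\C)/F$:
\begin{equation}\label{ricci}
K_{X\times V}^{-1}=\pi^\ast(K_X^{-1}\otimes\det\WW)\qquad\text{and}\qquad\rho=\pi^\ast(\rho_X+\theta).
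\end{equation}
Here $\theta$ is the curvature form of the metric that the volume form $\sigma^m$ of $\WW_x\simeq(V,j_x)$ defines on $\det\WW$. It does not depend on $g_X$.
\end{lem}

\noindent{\bf Proof.} {\bf (i)} The bundle of $(0,1)$-vectors is $T^{0,1}X\oplus F$. See the local sections $f$ of $F$ as vertical vector fields. They commute with each other, and $[\overline\zeta,f]=\dd_{\overline\zeta}f$ if $\overline\zeta$ is a $(0,1)$-field on $X$. This gives the first equivalence. Differentiating $(j+\ii)f=0$, we see that $\dd_{\overline\zeta}f\in F$ if and only if $(\dd_{\overline\zeta}j)f=0$. With $\overline\zeta=\xi+\ii J\xi$ and $f=v+\ii jv$, this reads $(\dd_{J\xi}j)j=\dd_\xi j$. As $j$ and $\dd j$ anticommute, it is the third condition of Definition \ref{period}.

{\bf (ii)} The form $\omega_X+\sigma$ is closed, nondegenerate and of type $(1,1)$. The translations of $V$ are holomorphic, so the $(1,0)$-parts of the constant vector fields are holomorphic. They identify the vertical tangent bundle with $\pi^\ast\WW$, whence the first formula. The volume form of $g$ is a constant multiple of $\omega_X^n\wedge\sigma^m$, with $n=\dim_\C X$. So, up to a constant, the metric of $K^{-1}_{X\times V}$ is the pull back of the product of those of $K_X^{-1}$ and $\det\WW$. Reminder \ref{ricciform} gives the second formula.\fin

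\subsection{Existence of Ricci-flat metrics}

\begin{te}\label{existence}
Let $\pi:\MM\to X$ be a holomorphic submersion from a compact complex manifold onto a K\"ahler manifold, whose fibres are complex tori of dimension $m$. Suppose that $c_1(\MM)=0$ in $H^2(\MM,\R)$, and that $\alpha$ is a closed real $(1,1)$-form on $\MM$ such that $\alpha^m$ has a non zero integral on the fibres.

Then there is a closed real $(1,1)$-form $\sigma$ on $\MM$, nondegenerate on the fibres, with the following property: each K\"ahler class $\kappa$ of $X$ contains exactly one K\"ahler form $\omega_X$ such that $\sigma+\pi^\ast\omega_X$ is a Ricci-flat pseudo-K\"ahler form. For $t$ large enough, the class $[\alpha]+t\pi^\ast\kappa$ contains a Ricci-flat pseudo-K\"ahler form.
\end{te}

\noindent{\bf Proof.} We first put $\MM$ locally in the form of Lemma \ref{local}. The holomorphic vector fields of the fibres form a holomorphic vector bundle $\WW$ of rank $m$ on $X$. Those whose time one flow is the identity form a bundle of lattices in $\WW$, whose local sections are holomorphic. So, above a small open set $U$, we get a lattice $\Lambda$ of holomorphic vertical fields, spanning a real vector space $V$ of dimension $2m$. The real torus $V/\Lambda$ acts on $\pi^{-1}(U)$ by biholomorphisms, simply transitively on each fibre.

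These local actions agree up to automorphisms of the torus. So the average $\alpha'$ of $\alpha$ under them is a closed real $(1,1)$-form defined on all of $\MM$. It is cohomologous to $\alpha$. Indeed the inclusion of the invariant forms in all forms induces an isomorphism in cohomology above each small $U$, hence on $\MM$ by Mayer--Vietoris, and averaging is a left inverse of this inclusion.

For $u,v\in V$, Cartan's formula shows that $\alpha'(u,\cdot\,)$ is closed and that $\alpha'(u,v)$ is constant. The form $\sigma$ so obtained on $V$ is nondegenerate, as $\alpha'^m$ and $\alpha^m$ have the same integral on a fibre. The $\alpha'$-orthogonal $\NN$ of the fibres is thus complementary to them. It is invariant, $J$-stable, and integrable since it is the common kernel of the closed forms $\alpha'(u,\cdot\,)$. Shrinking $U$, the translates of a local leaf of $\NN$ give a trivialisation $\pi^{-1}(U)=U\times V/\Lambda$ in which $J=J_X\oplus j$. By Lemma \ref{local}, $j$ is a period map for $\sigma$. Extended by zero on $\NN$, $\sigma$ is a closed $(1,1)$-form on $\MM$. The closed form $\alpha'-\sigma$ has the vertical vectors in its kernel, so it equals $\pi^\ast\alpha_X$ for some closed real $(1,1)$-form $\alpha_X$ on $X$.

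By (\ref{ricci}), for any K\"ahler form $\omega_X$, the Ricci form of $\sigma+\pi^\ast\omega_X$ is $\pi^\ast(\rho_X+\theta)$, with $\theta$ a fixed curvature form of $\det\WW$. It is exact, as $c_1(\MM)=0$. Besides, $\pi^\ast$ is injective in real cohomology: multiply by $\sigma^m$ and integrate along the fibres. So $-\theta$ represents $2\pi c_1(X)$, and Theorem \ref{yau} gives a unique $\omega_X\in\kappa$ with $\rho_X=-\theta$. For the last assertion, apply this to the class $[\alpha_X]+t\kappa$, which is K\"ahler for $t$ large.\fin

\begin{rem}
In definite signature this gives nothing new. If $\MM$ is K\"ahler with trivial canonical bundle, then $\pi$ is a holomorphic fibre bundle and $c_1(X)=0$, see \cite{tosatti-zhang}, Theorem 1.3.
\end{rem}

\section{Closed manifolds with holonomy $\SU(p,q)$}

\subsection{The main theorem}\label{statement}

\begin{notation}\label{data} We take the following data:\smallskip

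-- a compact K\"ahler manifold $X$ of complex dimension $n\geqslant1$, with universal cover $\widetilde X$;\smallskip

-- a holomorphic map $\varphi:X\to\PP^k$, $k\geqslant1$, whose image lies in no hyperplane;\smallskip

-- a real vector space $E$ of dimension $r\geqslant1$, with a lattice $E_\Z$ and a nondegenerate symmetric bilinear form $b$ of signature $(r_+,r_-)$;\smallskip

-- a morphism $\chi:\pi_1(X)\to\SO(E,b)$ whose image preserves $E_\Z$.\smallskip

\noindent We set $V:=\C^{k+1}\otimes_\R E$, $\Lambda:=\Z[\ii]^{k+1}\otimes E_\Z$, and
$$\MM:=(\widetilde X\times V/\Lambda)/\pi_1(X),$$
where $\pi_1(X)$ acts on $V$ through $\chi$. The main case is $E=\R$, $b=\pm1$. Then $\chi$ is trivial and $\MM=X\times\TT^{2k+2}$.
\end{notation}

\begin{te}\label{main}
With Notation \ref{data}, suppose that $K_X\simeq\varphi^\ast\OO(2r)$. In any K\"ahler class of $X$, let $g_X$ be the metric with $\rho_X=-2r\varphi^\ast\omega_{FS}$.\smallskip

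\noindent{\bf (i)} The manifold $\MM$ carries a complex structure with trivial canonical bundle, and a Ricci-flat pseudo-K\"ahler metric $g=g_X+\gamma$ of complex signature:
$$(p,q)=(n+kr_++r_-\,,\ kr_-+r_+).$$

\noindent{\bf (ii)} If $\chi$ is trivial, $g$ is geodesically complete.\smallskip

\noindent{\bf (iii)} Suppose that no non zero $g_X$-parallel complex subbundle of $TX$ is contained in $\ker\dd\varphi$; this holds as soon as $\dd\varphi$ is injective at one point. Then the holonomy group of $g$ is $\SU(p,q)$.
\end{te}

For $E=\R$, the signature is $(n+k,1)$ if $b=1$ and $(n+1,k)$ if $b=-1$. In case {\bf (iii)}, as $p+q\geqslant3$, the algebra of parallel endomorphisms of $g$ is $\R\Id\oplus\R J$.

\begin{example}\label{curve}
Take an integer $c\geqslant1$ and a polynomial $f$ of degree $4c+4$ with simple roots. Let $X$ be the hyperelliptic curve $w^2=f(z)$, of genus $2c+1$, and $\varphi=[1:z^c]$. Here Yau's theorem is not needed. With $(u_0,u_1)\in\C^2/\Z[\ii]^2$, the metric:
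$$g=\frac{(1+|z|^{2c})^2}{|w|^2}\,|\dd z|^2+|\dd u_0|^2+|\dd u_1|^2-2\,\frac{|\dd u_0+\overline z^{\,c}\,\dd u_1|^2}{1+|z|^{2c}}$$
is smooth and complete on $X\times\TT^4$, with holonomy $\SU(2,1)$. The underlying complex threefold is a generalised Calabi--Gray manifold in the sense of \cite{fei}, and $g_X$ is the minimal surface metric used there.
\end{example}

\begin{example}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $\delta=n+2+2c$, $c\geqslant1$. As $K_X=\OO(2c)$, we may take for $\varphi$ the finite map given by $n+1$ general forms of degree $c$. So $X\times\TT^{2n+2}$ has a metric with holonomy $\SU(2n,1)$. Its first Pontryagin class is $(n+2-\delta^2)h^2$, with $h$ the hyperplane class; for $n\geqslant2$ it is non zero in real cohomology.
\end{example}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

\noindent{\bf Proof of (i) and (ii).} Let $\langle\,\cdot\,,\cdot\,\rangle$ be the real Euclidean product of $\C^{k+1}$. For $x\in X$, let $\ell_x\subset\C^{k+1}$ be the line $\varphi(x)$, $Q_x$ its orthogonal, and $P_x$ the orthogonal projection on $\ell_x$. The endomorphisms of $\C^{k+1}$ act on $V$ through its first factor. We set:
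$$\sigma:=\langle\ii\,\cdot\,,\cdot\,\rangle\otimes b,\qquad j:=\ii(\Id-2P),\qquad\text{so that}\quad\gamma=\langle\,\cdot\,,(\Id-2P)\,\cdot\,\rangle\otimes b.$$
Thus $V$ is the $\gamma_x$-orthogonal sum of $W_-:=\ell_x\otimes E$, where $j_x=-\ii$, and of $W_+:=Q_x\otimes E$, where $j_x=\ii$. Their complex signatures are $(r_-,r_+)$ and $(kr_+,kr_-)$. Clearly $j^2=-\Id$ and $j$ preserves $\sigma$.

Write $\dd_\xi P=\beta_\xi+\beta_\xi^\ast$, where $\beta_\xi\in\Hom_\C(\ell_x,Q_x)$ is the differential $\dd\varphi(\xi)$, and $\beta_\xi^\ast$ its Euclidean adjoint. Then:
\begin{equation}\label{defA}
A_\xi:=-\tfrac12\,j\,\dd_\xi j=-(\Id-2P)\,\dd_\xi P=\beta_\xi^\ast-\beta_\xi .
\end{equation}
As $\varphi$ is holomorphic, $\beta_{J\xi}=\ii\beta_\xi$. So $A_{J\xi}=-\ii\beta_\xi^\ast-\ii\beta_\xi=jA_\xi$, which means that $j$ is a period map. The image of $\chi$ preserves $\sigma$ and commutes with $j$. Hence the pseudo-K\"ahler structure that Lemma \ref{local} gives on $\widetilde X\times V$ descends to $\MM$.

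Identify $\C^{k+1}\otimes_\R\C$ with $\C^{k+1}\oplus(\C^{k+1})^\ast$ by the Hermitian product. Then $F=(\ell\oplus\ell^\circ)\otimes E$, with $\ell^\circ$ the annihilator of $\ell$. Therefore:
$$\WW=\bigl((\C^{k+1}/\ell)\oplus\ell^\ast\bigr)\otimes E\qquad\text{and, as $\det\chi=1$,}\qquad\det\WW=\varphi^\ast\OO(2r).$$
The form $\theta$ is the pull back of the form obtained for $X=\PP^k$ and $\varphi=\Id$. The latter is a ${\rm U}(k+1)$-invariant curvature form of $\OO(2r)$, so $\theta=2r\varphi^\ast\omega_{FS}$. By (\ref{ricci}), $K_\MM$ is trivial and $\rho=0$. This is {\bf (i)}.

Suppose that $\chi$ is trivial and let $(x(t),v(t))$ be a geodesic. The constant fields of $V$ are Killing fields, so the linear form $\gamma_{x(t)}(\dot v,\cdot\,)$ is constant. As $X$ is compact, $\dot v$ is bounded in $V$. As $g_X(\dot x,\dot x)+\gamma(\dot v,\dot v)$ is constant and $g_X$ is definite, $\dot x$ is bounded too. So the velocity stays in a compact subset of $T\MM$, which gives {\bf (ii)}.\fin

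For {\bf (iii)} we work on $\widetilde X\times V$, along $\widetilde X\times\{0\}$. The tangent space at $x$ is $H\oplus W$, with $H=T_x\widetilde X$ and $W=(V,j_x)=W_-\oplus W_+$. We denote by $\hh_x$ the holonomy algebra at $x$.

\begin{remnot}\label{hat}
Let $T'$ and $T''$ be non zero, nondegenerate, orthogonal, $J$-stable subspaces of $H\oplus W$. If $f:T'\to T''$ is $J$-linear, we denote by $\widehat f$ the $g$-skew adjoint endomorphism that equals $f$ on $T'$, maps $T''$ to $T'$ and vanishes on $(T'\oplus T'')^\perp$. {\em These $\widehat f$ generate the Lie algebra $\su(T'\oplus T'')$.} Indeed they form the odd part $\mathfrak p$ of a $\Z/2$-grading of this simple algebra, and $\mathfrak p+[\mathfrak p,\mathfrak p]$ is a non zero ideal.
\end{remnot}

\begin{lem}\label{nomizu}
For $u\in V$, let $f_u:H\to W$ be the $J$-linear map $\xi\mapsto A_\xi u$, and $B_u:=\widehat{f_u}$. Then for all $u,v\in V$:
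$$R(u,v)=[B_u,B_v]\qquad\text{and}\qquad[B_u,\hh_x]\subset\hh_x.$$
\end{lem}

\noindent{\bf Proof.} Let $(\xi_a)_{a=1}^{2n}$ be a real orthonormal basis of $H$ and $A_a:=A_{\xi_a}$. By (\ref{defA}), $\dd_\xi\gamma=2\gamma(\,\cdot\,,A_\xi\,\cdot\,)$. So for constant fields $u,v\in V$, and fields $\xi,\eta$ on $\widetilde X$, the Koszul formula gives:
\begin{equation}\label{koszul}
D_\xi\eta=D^X_\xi\eta,\qquad D_\xi u=D_u\xi=A_\xi u,\qquad D_uv=-\sum_a\gamma(A_au,v)\,\xi_a.
\end{equation}
So $D_u$ acts as $B_u$ on the translation invariant vector fields. As $[u,v]=0$, the first formula follows. The holonomy algebras form a parallel, translation invariant subbundle of the endomorphism bundle. If $S$ is a translation invariant section of it, $D_uS=[B_u,S]$ is again a section of it.\fin

\noindent{\bf Proof of (iii).} By Reminder \ref{ricciform} the holonomy group lies in $\SU(p,q)$, which is connected. So it suffices to show that $\hh_x\supset\su(H\oplus W)$.

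For $s\in\ell_x\smallsetminus\{0\}$, $y\in Q_x$ and $C\in\End(E)$, let $f_{s,y,C}:W_-\to W_+$ be the $J$-linear map sending each $s\otimes e$ to $y\otimes Ce$. For fixed $s$, these maps span over $\R$ all the $J$-linear maps $W_-\to W_+$. We set:
$$Q'_x:=\{y\in Q_x\,;\ \widehat{f_{s,y,C}}\in\hh_x\text{ for all $s$ and all $C$}\}.$$
It is a complex subspace of $Q_x$, since $f_{s,\ii y,C}=f_{\ii s,y,C}$.\\

\noindent{\em Claim 1.} For all $\xi\in H$, $\beta_\xi(\ell_x)\subset Q'_x$.\medskip

\noindent{\em Proof.} Take a unit vector $s\in\ell_x$ and set $y_a:=\beta_{\xi_a}s$. As $\beta_{J\xi}=\ii\beta_\xi$, the real span of the $y_a$ is the sum of the spaces $\beta_\xi(\ell_x)$, whatever $s$ is. Take $u=s\otimes e_1$ and $v=y\otimes e_2$, with $y\in Q_x$. By (\ref{defA}):
$$A_au=-y_a\otimes e_1\in W_+\qquad\text{and}\qquad A_av=(\beta_{\xi_a}^\ast y)\otimes e_2\in W_-.$$
By Lemma \ref{nomizu} and (\ref{koszul}), for $\xi\in H$ and $w\in W$:
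\begin{align*}
R(u,v)\xi&=\sum_a\bigl(\gamma(A_av,A_\xi u)-\gamma(A_au,A_\xi v)\bigr)\xi_a,\\
R(u,v)w&=\sum_a\bigl(\gamma(A_au,w)A_av-\gamma(A_av,w)A_au\bigr).
\end{align*}
As $W_+\perp W_-$, the first sum vanishes, and the second one shows that $R(u,v)$ maps $W_\pm$ to $W_\mp$. Moreover $\gamma(A_av,s\otimes e)=-\langle y,y_a\rangle\,b(e_2,e)$. So the element $R(u,v)$ of $\hh_x$ is $\widehat{f_{s,y',C}}$, with:
$$y'=-\sum_a\langle y,y_a\rangle\,y_a\qquad\text{and}\qquad C=b(e_2,\cdot\,)\,e_1.$$
As $\langle\,\cdot\,,\cdot\,\rangle$ is definite, $y'$ runs over the whole real span of the $y_a$ when $y$ runs over $Q_x$. Finally such endomorphisms $C$ span $\End(E)$. The claim follows.\\

\noindent{\em Claim 2.} $\su(W)\subset\hh_x$.\medskip

\noindent{\em Proof.} By (\ref{koszul}), along $\widetilde X\times\{0\}$ the bundles $H$ and $W$ are parallel. The connection of $W$ is the product of the connection $\dd+\beta^\ast-\beta$ on $\C^{k+1}$ and of the trivial connection on $E$. The former preserves $\ell$ and $Q$: it is $P\dd$ on $\ell$ and $(\Id-P)\dd$ on $Q$. If $\tau$ is its parallel transport along some path, that of $g$ sends $\widehat{f_{s,y,C}}$ to $\widehat{f_{\tau s,\tau y,C}}$. Parallel transport preserves the holonomy algebras, so $Q'$ is a smooth, parallel subbundle of $Q$.

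Thus $\ell\oplus Q'$ is stable by $\dd+\beta^\ast-\beta$. It is stable by $\beta^\ast$, whose image lies in $\ell$, and by $\beta$, after Claim 1. So it is stable by $\dd$, that is to say it is a constant complex subspace of $\C^{k+1}$. It contains all the lines $\varphi(x)$, so it is $\C^{k+1}$, and $Q'=Q$. Conclude by Remark \ref{hat}, applied to $W_-$ and $W_+$.\\

\noindent{\em Claim 3.} For all $u\in V$, $B_u\in\hh_x$.\medskip

\noindent{\em Proof.} If $S\in\su(W)$ and $f:H\to W$ is $J$-linear, then $[S,\widehat f\,]=\widehat{Sf}$. So by Claim 2 and Lemma \ref{nomizu}, $\hh_x$ contains $[S',[S,B_u]]=\widehat{S'Sf_u}$ for all $S,S'\in\su(W)$. The Casimir element of $\su(W)$ acts on $W$ as a non zero real scalar. So $\Id_W$ is a real linear combination of products $S'S$, and $\widehat{f_u}\in\hh_x$.\\

To finish, let $\mathfrak m_x$ be the space of the $J$-linear maps $f:H\to W$ such that $\widehat f$ and $\widehat{Jf}$ both lie in $\hh_x$. It is stable under composition with $J$ and with $\su(W)$. As $\dim_\C W\geqslant2$, these generate the associative algebra $\End_\C(W)$. So $\mathfrak m_x$ consists of all the $J$-linear maps that vanish on some complex subspace $H_{0,x}$ of $H$.

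By Claim 3, and as $Jf_u=-f_{ju}$, each $f_u$ lies in $\mathfrak m_x$. So $A_\xi=0$ for $\xi\in H_{0,x}$, {\em i.e.\@} $H_{0,x}\subset\ker\dd\varphi$. By their definition, the spaces $H_{0,x}$ are preserved by parallel transport and by $\pi_1(X)$. They form a parallel complex subbundle of $TX$, which is zero by assumption. So $\hh_x$ contains $\widehat f$ for every $J$-linear $f:H\to W$. By Remark \ref{hat}, $\hh_x\supset\su(H\oplus W)$.\fin

\begin{rem}
The Bochner principle fails on these manifolds. Take $\chi$ trivial. As $F$ is not constant, the $(1,0)$-part of a suitable vector of $F_x$ is a holomorphic vector field on $\MM$ that vanishes above $x$, but not everywhere. It is parallel for no connection. By Yau's theorem and the Bochner formula, it follows that $(\MM,J)$ admits no definite K\"ahler metric.
\end{rem}

\subsection{Topological consequences}\label{consequences}

\begin{prop}\label{above}
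Let $Y$ be a projective manifold of dimension $\nu\geqslant1$, and take integers $n\geqslant\nu$, $k\geqslant\nu$ and $r\geqslant1$. There are a smooth ample divisor $X$ in $Y\times\PP^{n-\nu+1}$ and a map $\varphi:X\to\PP^k$ satisfying all the assumptions made on $X$ and $\varphi$ in Theorem \ref{main}, including that of {\bf (iii)}. The Betti number $b_n(X)$ may be taken arbitrarily large.
\end{prop}

\begin{reminder}\label{lefschetz} We use two classical results, see \cite{lazarsfeld} \S3.1 and \S4.2. {\em Lefschetz:} if $X$ is a smooth ample divisor of dimension $n$ in a projective manifold $Z$, then $\pi_i(X)\to\pi_i(Z)$ is bijective for $i<n$ and onto for $i=n$. {\em Akizuki--Nakano:} if $L$ is an ample line bundle on a projective manifold $Z$, then $H^i(Z,\Omega^t_Z\otimes L^{-1})=0$ for $i+t<\dim Z$.
\end{reminder}

\noindent{\bf Proof of Proposition \ref{above}.} Set $N:=n-\nu+1\geqslant1$ and $Z:=Y\times\PP^N$. Take a very ample line bundle $L$ on $Y$, with $h^0(L)\geqslant k+1$ and $L^{2r}\otimes K_Y^{-1}$ very ample. As $k\geqslant\nu$, $k+1$ general sections of $L$ define a finite map $\psi:Y\to\PP^k$ whose image lies in no hyperplane. By Bertini's theorem, the very ample bundle $(L^{2r}\otimes K_Y^{-1})\boxtimes\OO(N+1)$ has a section whose zero divisor $X$ is smooth and connected. The projection $\pr:X\to Y$ is onto. We set $\varphi:=\psi\circ\pr$. By adjunction:
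$$K_X\simeq\pr^\ast L^{2r}=\varphi^\ast\OO(2r).$$
Besides $b_n(X)\geqslant h^0(K_X)\geqslant h^0(L^{2r})$, which is as large as we wish.

Suppose that $H_0\subset\ker\dd\varphi$ is a parallel complex subbundle of rank $t>0$. As $\psi$ is generically an immersion, $H_0\subset\ker\dd\!\pr$ on a dense open set, hence everywhere. So $t\leqslant n-\nu<n$, and $n\geqslant2$. Locally, $H_0$ is tangent to a de Rham factor of $g_X$. This factor is Ricci-flat, since $\rho_X=-2r\varphi^\ast\omega_{FS}$. So $L_0:=\det H_0$ is a flat unitary line bundle. As $\pi_1(X)=\pi_1(Z)=\pi_1(Y)$, it is the pull back of a flat bundle on $Y$; we still denote by $L_0$ its pull back to $Z$.

The orthogonal projection $TX\to H_0$ is parallel, hence holomorphic. Its $t$-th exterior power is a holomorphic $t$-form $\eta$ with values in $L_0$, which does not vanish on $H_0$. Consider the exact sequences:
$$0\to\Omega_X^{t-1}(-X)\to{\Omega^t_Z}_{|X}\to\Omega^t_X\to0,\qquad 0\to\Omega^t_Z(-X)\to\Omega^t_Z\to{\Omega^t_Z}_{|X}\to0,$$
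tensored by $L_0$. As $t<n$, the $H^1$ of their left terms vanishes by the Akizuki--Nakano theorem. So $\eta$ is the restriction of an $L_0$-valued holomorphic $t$-form on $Z$. As $\PP^N$ has no non zero holomorphic form of positive degree, this form comes from $Y$. So $\eta$ vanishes on $H_0\subset\ker\dd\!\pr$, a contradiction.\fin

\begin{cor}\label{topology}
{\bf (a)} Every projective manifold of dimension $\nu\geqslant1$ is a homotopy retract of a closed manifold with holonomy $\SU(3\nu,1)$.\smallskip

\noindent{\bf (b)} For every projective group $G$ and every $p\geqslant4$, some closed manifold with holonomy $\SU(p,1)$ has fundamental group $G\times\Z^6$. In particular, such fundamental groups need not be residually finite, nor linear.\smallskip

\noindent{\bf (c)} For each $(p,q)$ with $pq\geqslant2$, the closed manifolds with holonomy $\SU(p,q)$ have unbounded Betti numbers.\smallskip

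\noindent{\bf (d)} Some closed manifolds with holonomy $\SU(p,q)$ have an infinite fundamental group with Kazhdan's property {\rm (T)}.\smallskip

\noindent In {\bf (a)}, {\bf (b)} and {\bf (c)} the metrics may be taken geodesically complete.
\end{cor}

\noindent{\bf Proof.} Each time, we apply Theorem \ref{main} to the $X$ of Proposition \ref{above}. In {\bf (a)}--{\bf (c)}, $E=\R$, so $\MM=X\times\TT^{2k+2}$ and $g$ is complete.

{\bf (a)} Take $n=2\nu$, $k=\nu$ and $b=1$. As $Y$ is a CW-complex of dimension $n$, by Reminder \ref{lefschetz} the inclusion of $Y\times\{{\rm point}\}$ in $Z$ is homotopic to a map with values in $X$. This map is a right homotopy inverse of $\pr$.

{\bf (b)} By Lefschetz's theorem, $G$ is the fundamental group of a projective surface $Y$. Take $n=p-2$, $k=2$ and $b=1$. Then $\pi_1(X)=G$. Projective groups that are not residually finite, hence not linear, were built by Toledo \cite{toledo}.

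{\bf (c)} Changing $g$ into $-g$, we may suppose that $p\geqslant2$. Take $Y=\PP^1$, $n=p-1$, $k=q$ and $b=-1$.

{\bf (d)} Take a central division algebra of degree 5 over $\Q(\ii)$, with an involution of the second kind of signature $(3,2)$. Its special unitary group is an anisotropic $\Q$-form of $\SU(3,2)$. So it contains a torsion free cocompact lattice $\Gamma$, whose adjoint action $\chi$ preserves a lattice $E_\Z$ of $E:=\su(3,2)$; see \cite{morris} for these facts. Let $b$ be the Killing form, and $Y$ the quotient of the symmetric space of $\SU(3,2)$ by $\Gamma$. It is projective, of dimension 6. With $n=k=6$, we get $\pi_1(X)=\Gamma$. Then $\pi_1(\MM)=\Lambda\rtimes\Gamma$ is a cocompact lattice of $V\rtimes\SU(3,2)$. This group has property (T), since $\SU(3,2)$ is simple of real rank two and fixes no non zero vector of $V$ \cite{wang}. So do its lattices.\fin

\begin{rem}
The range of signatures in {\bf (c)} is the best possible among indefinite ones: by \cite{petean}, the Betti numbers are bounded for $(p,q)=(1,1)$.
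\end{rem}

\section{The other algebras of parallel endomorphisms}

The equation $\ric=0$ could be solved above because the orbits of a torus contain all the negative directions. Let us see what this assumption gives for each type of \cite{boubel}. We only need to recall that each of the five types of neutral signature contains a self adjoint complex structure, or a skew adjoint endomorphism $L$ with $L^2=\Id$.

\begin{de}
A free isometric action of a torus $\TT$ on $(\MM,g)$ is {\em stationary} if the orthogonal $\NN$ of the bundle $\VV$ tangent to its orbits is positive definite.
\end{de}

The Laplacian of $g$ is then elliptic on $\TT$-invariant functions.

\begin{prop}\label{others}
Let $(\MM,g)$ be closed, with a stationary action of $\TT$.\smallskip

\noindent{\bf (i)} If $\TT$ preserves a parallel self adjoint complex structure, or a parallel skew adjoint $L$ with $L^2=\Id$, then $\MM$ is diffeomorphic to a torus.\smallskip

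\noindent{\bf (ii)} Suppose that $\TT$ preserves a pseudo-K\"ahler structure $J$ and has complex orbits. Then $X=\MM/\TT$ is K\"ahler and $g$ is locally as in Lemma \ref{local}. If $\ric=0$, then $K_X$ has the same real Chern class as a base point free line bundle whose integral Chern class is even.\smallskip

\noindent{\bf (iii)} If $\TT$ preserves a pseudo-hyperk\"ahler structure $(J_1,J_2,J_3)$ and has quaternionic orbits, then $g$ is locally the product of a flat metric and of a definite hyperk\"ahler metric.
\end{prop}

\noindent{\bf Proof.} Let $V$ be the Lie algebra of $\TT$, seen as a space of vector fields.

{\bf (i)} Let $I$ be a self adjoint complex structure as in the statement. As $g(I\,\cdot\,,I\,\cdot\,)=-g$, $I\NN$ is negative definite. So $(\VV+I\VV)^\perp=\NN\cap I\NN=\{0\}$. The fields $u$ and $Iu$, for $u\in V$, thus span $T\MM$. They commute, since the fields $u$ are holomorphic and commute. So a connected abelian group acts transitively on $\MM$, which is a torus.

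Now let $L$ be as in the statement. The bundles $E^\pm=\ker(L\mp\Id)$ are parallel, hence integrable, and each is its own orthogonal. So $(E^++\VV)^\perp=E^+\cap\NN=\{0\}$. Thus $V$ induces, on each local leaf space of $E^+$, commuting vector fields that span its tangent bundle. Their flows are locally transitive, so the space $V^+=\{u\in V\,;\,u_x\in E^+_x\}$ does not depend on $x$. The projection $T\MM\to T\MM/E^+\simeq V/V^+$ is a closed 1-form, as it is dual to commuting fields. The same holds for $E^-$. So $\MM$ has a coframe of closed 1-forms; the dual frame is commutative and $\MM$ is a torus.

{\bf (ii)} The form $\omega$ is invariant and nondegenerate on the orbits, and $\NN$ is their $\omega$-orthogonal. As in the proof of Theorem \ref{existence}, $\sigma=\omega_{|V}$ is constant and $\NN$ is integrable. Its leaves are K\"ahler submanifolds, permuted by $\TT$, and they give a K\"ahler structure on $X$. So locally $g=g_X+\gamma$, for a period map $j:X\to\End(V)$. If $\ric=0$, (\ref{ricci}) gives $c_1(K_X)=c_1(\det\WW)$ in $H^2(X,\R)$. The bundle $\WW$ is a holomorphic quotient of a trivial bundle, so $\det\WW$ is base point free. It is trivial as a real bundle, so $c_1(\WW)\equiv w_2(\WW)=0$ modulo 2.

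{\bf (iii)} The three K\"ahler forms are constant on $V$. On a quaternionic subspace they determine the $J_a$ and the metric. So $\gamma$ is constant, and {\bf (ii)} gives the result.\fin

Point {\bf (ii)} shows that, for trivial $\chi$, a positivity and a parity assumption on $K_X$ such as those of Theorem \ref{main} cannot be avoided.

\begin{importantrem}
We do not classify the closed manifolds with holonomy $\SU(p,q)$. All those built here are flat torus bundles, so their fundamental group is infinite. We do not know whether a closed {\em simply connected} manifold may have holonomy $\SU(p,q)$ with $pq>0$.
\end{importantrem}

\end{document}
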